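\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Real zeros of Hecke cusp forms high in the cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
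Let $f$ be a Hecke cusp form of weight $k$ for $\mathrm{SL}_2(\mathbb{Z})$.
Ghosh and Sarnak conjectured that for $\sqrt{k\log k}\ll Y=o(k)$, almost all zeros of $f$ above height $Y$ lie on the lines $\Re z=0$ and $\Re z=\frac12$, half on each.
We prove that for a density one set of forms, almost all of these zeros do lie on the two lines, and that they split evenly at almost all heights.
This holds whenever $Y$ is large compared with $\sqrt{k}(\log\log k)^{1/4}$, and we show that this threshold is sharp.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Zeros of Hecke cusp forms}

A modular form of weight $k$ for $\mathrm{SL}_2(\ZZ)$ has about $k/12$ zeros on the modular surface.
For a general form their position is unrestricted, but for distinguished forms it is not.
Rankin and Swinnerton-Dyer \cite{RSD} located all zeros of the Eisenstein series on the arc $|z|=1$.
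The zeros of Hecke cusp forms, by contrast, equidistribute with respect to hyperbolic area as $k\to\infty$.
Rudnick \cite{Ru} reduced this to the equidistribution of mass, which was established by Holowinsky and Soundararajan \cite{HS}.

A different picture emerges in the shrinking regions
$$
\mathcal{F}_Y=\left\{z\in\HH\;:\;-\tfrac12<\Re z\le \tfrac12,\ \Im z>Y\right\}.
$$
Let $N_f(Y)$ be the number of zeros of a Hecke cusp form $f$ in $\mathcal{F}_Y$, counted with multiplicity.
Ghosh and Sarnak \cite{GS} proved that $N_f(Y)\asymp k/Y$ for $\sqrt{k\log k}\ll Y=o(k)$, which agrees with the area of $\mathcal{F}_Y$.
They observed, however, that these zeros do not appear to spread out horizontally at all.

\subsection{Real zeros}

The form $f$ is real valued on the lines $\Re z=0$ and $\Re z=\frac12$, and its zeros on these lines are called \emph{real}.
Let $R^{0}_f(Y)$ and $R^{1/2}_f(Y)$ count the zeros in $\mathcal{F}_Y$ on the two lines, and let $R_f(Y)$ be their sum.
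Ghosh and Sarnak conjectured that, in the range above,
\begin{equation}\label{eq-conj1}
R_f(Y)\sim N_f(Y),
\end{equation}
and more precisely that
\begin{equation}\label{eq-conj2}
R^{0}_f(Y)\sim R^{1/2}_f(Y)\sim \tfrac12 N_f(Y).
\end{equation}

For individual forms, the lower bounds for $R_f(Y)$ due to Ghosh and Sarnak \cite{GS} and to Matom\"aki \cite{Ma} stop at about $(k/Y)^{1/2}$.
The obstacle is that nobody can exclude a form whose Hecke eigenvalues $\lambda_f(p)$ are extremely small at all the relevant primes.
For typical forms much more is known.
Lester, Matom\"aki and Radziwi{\l}{\l} \cite{LMR} showed that, outside a proportion $\epsilon$ of the forms, each line carries at least a proportion $c(\epsilon)>0$ of the zeros in $\mathcal{F}_Y$.
Related results in half-integral weight are due to J\"a\"asaari \cite{Ja}.

Passing from a positive proportion to an asymptotic formula meets a new difficulty.
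The zeros in $\mathcal{F}_Y$ are governed by $\lambda_f(n)$ with $n$ as large as about $\sqrt{k}$, and most such $n$ have a prime factor whose size is a power of $k$.
At such a prime the trace formula gives only a bounded number of moments of $\lambda_f(p)$, and these do not rule out that $\lambda_f(p)=0$ for a positive proportion of the forms.
This leaves the following question.

\begin{question}
Does the conjecture of Ghosh and Sarnak hold for almost all Hecke cusp forms, and down to which height?
\end{question}

\subsection{Main results}

We answer this question for \eqref{eq-conj1}, and we obtain \eqref{eq-conj2} at almost all heights.
Let $H_k$ be the set of normalized Hecke cusp forms of weight $k$, and put
$$
Y_k=\sqrt{k}\,(\log\log k)^{1/4}.
$$
We write $A\lll B$ when $A/B\to0$ as $k\to\infty$.

\begin{theorem}\label{thm-real}
There are subsets $H_k^*\subset H_k$ with $|H_k^*|\sim|H_k|$ which have the following property.
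For any $Y=Y(k)$ satisfying
$$
Y_k\lll Y\lll k
$$
we have, uniformly for $f\in H_k^*$,
$$
R_f(Y)\sim N_f(Y)\sim\frac{k}{4\pi Y}.
$$
Moreover, all but $o(k/Y)$ of the zeros of $f$ in $\mathcal{F}_Y$ are simple.
\end{theorem}

The same sets $H_k^*$ are used in all the statements below.

\begin{theorem}\label{thm-split}
Let $Y_k\lll Y'\lll Y''\le k/\log k$.
Then, uniformly for $f\in H_k^*$ and $x\in\{0,\frac12\}$,
$$
\frac{1}{\log (Y''/Y')}\int_{Y'}^{Y''}
\left|\frac{R^{x}_f(Y)}{N_f(Y)}-\frac12\right|\frac{\mathrm{d}Y}{Y}
\xrightarrow{k\to\infty}0.
$$
\end{theorem}

The interval $[k/\log k,k]$ is a negligible part of $[\sqrt{k\log k},k]$ for the measure $\mathrm{d}Y/Y$, so we get the following.

\begin{corollary}\label{cor-GS}
For $f\in H_k^*$, the asymptotic \eqref{eq-conj1} holds throughout the conjectured range.
The asymptotic \eqref{eq-conj2} holds for all $Y\in[\sqrt{k\log k},k]$ outside a set, depending on $f$, of logarithmic density $o(1)$.
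\end{corollary}

\begin{remarks}
\text{}
\begin{enumerate}
\item The conjecture was made for every form, and we do not prove it for every form. We discard, among others, the forms for which $\lambda_f(2)$ is very close to $0$.
\item We also do not prove \eqref{eq-conj2} at every height. By \eqref{eq-R0} below, for $f\in H_k^*$ it is equivalent to cancellation in a two-point correlation of the signs of $\lambda_f(n)$.
\end{enumerate}
\end{remarks}

Our last result shows that $Y_k$ is the true threshold.
Let $(\xi_h)_{h\in\ZZ}$ be independent standard Gaussian variables, let $\beta>0$, and consider the random points $(h,\xi_h-\beta h^2)$ in the plane.
For $j\ge1$ let $e_j(\beta)$ be the probability that the line through the points with $h=0$ and $h=j$ passes strictly above all the other points.
For $\tau>0$ define
$$
\sigma^2=\frac12+\frac{\pi^2}{12},\qquad
E_j(\tau)=\int_0^1 e_j\!\left(\frac{4\pi^2\tau^2}{\sigma u^2}\right)\mathrm{d}u,
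$$
$$
\rho_-(\tau)=\sum_{j\text{ odd}}E_j(\tau),\qquad
\rho_+(\tau)=\rho_-(\tau)+2\sum_{j\text{ even}}E_j(\tau).
$$

\begin{theorem}\label{thm-threshold}
Fix $\tau>0$ and let $Y=\tau Y_k$.
Uniformly for $f\in H_k^*$ we have $N_f(Y)\sim k/(4\pi Y)$ and
$$
\rho_-(\tau)-o(1)\le\frac{R_f(Y)}{N_f(Y)}\le\rho_+(\tau)+o(1).
$$
Here $0<\rho_-(\tau)\le\rho_+(\tau)<1$.
Both functions tend to $0$ as $\tau\to0$ and to $1$ as $\tau\to\infty$.
\end{theorem}

\subsection{Proof plan and paper structure}

As in \cite{GS}, we detect zeros by finding heights at which one term of the Fourier expansion outweighs all the others.
Near height $Y$ this happens for the $n$-th term when the fluctuations of $\log|\lambda_f(m)|$ around $m=n$ are small compared with $Y^2/k$.
The function $\log|\lambda_f|$ is additive, so its fluctuations should have size $\sqrt{\log\log k}$, and this explains $Y_k$.
For a fixed form, the distribution of this function was studied by Luca, Radziwi{\l}{\l} and Shparlinski \cite{LRS}.
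We need it at integers smaller than the weight.

Section~\ref{sec-coef} supplies the necessary information about primes.
Primes below $k^\eta$ are handled by the trace formula.
For larger primes we average over the primes instead.
The automorphy of all symmetric powers, due to Newton and Thorne \cite{NT}, combined with the large sieve argument of Duke and Kowalski \cite{DK}, shows that the Sato--Tate law has already set in at $k^\eta$ for almost every form.

Section~\ref{sec-zeros} turns this into statements about zeros.
Theorem~\ref{thm-real} follows from the Tur\'an--Kubilius inequality, and Theorem~\ref{thm-threshold} from a limit theorem for the Newton polygon of $f$.
For Theorem~\ref{thm-split} we use Tao's entropy decrement argument \cite{Ta}, in the form given by Tao and Ter\"av\"ainen \cite{TT}.
We include that argument because our multiplicative functions vary with $k$.

\subsection{Notations for modular forms}

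The weight $k$ is even and large, and $\kappa=(k-1)/2$.
We have $|H_k|=k/12+O(1)$.
For $f\in H_k$ we write
$$
f(z)=\sum_{n\ge1}\lambda(n)n^{\kappa}q^n,\qquad q=e(z)=e^{2\pi iz}.
$$
Here $\lambda=\lambda_f$ is real and multiplicative, with $\lambda(1)=1$.
By Deligne's theorem there are angles $\theta_p\in[0,\pi]$ such that
$$
\lambda(p^a)=U_a(\theta_p),\qquad U_a(\theta)=\frac{\sin((a+1)\theta)}{\sin\theta}.
$$
In particular $|\lambda(p^a)|\le a+1$ and $|\lambda(n)|\le n$.
The $U_a$ span a dense subspace of $C[0,\pi]$, and they are orthonormal for the Sato--Tate measure $\mathrm{d}\mu=\frac2\pi\sin^2\theta\dd\theta$.
The expansion $\log|2\cos\theta|=\sum_{m\ge1}(-1)^{m-1}\cos(2m\theta)/m$ gives
$$
\int_0^\pi\log^2|2\cos\theta|\dd\mu=\sigma^2.
$$

We often regard $f$ as a function of $q$ in the unit disc.
It has a simple zero at $q=0$, its zeros in $\mathcal{F}_Y$ are those with $0<|q|<e^{-2\pi Y}$, and the lines $\Re z=0$ and $\Re z=\frac12$ become the positive and negative real axes.

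\subsection{Further notations}

We put $\LL=\log\log k$.
The letter $p$ denotes a prime, and $\sum^\flat$ is a sum over squarefree integers.
The symbols $o$, $\sim$ and $\lll$ refer to $k\to\infty$.
A parameter called fixed does not depend on $k$, and terms $o(1)$ may depend on it.

\section{The Fourier coefficients of a typical form}\label{sec-coef}

\subsection{Main result of the section}

Let $\delta=\LL^{-2}$.
To $f\in H_k$ we attach the additive function $g$ and the multiplicative function $\varsigma$ given by
$$
g(p^a)=\log\max\left(|\lambda(p^a)|,\delta\right),\qquad
\varsigma(p^a)=\begin{cases}-1&\lambda(p^a)<0,\\ \phantom{-}1&\lambda(p^a)\ge0.\end{cases}
$$
Thus $\log|\lambda(n)|\le g(n)$ for all $n$, and
\begin{equation}\label{eq-g_bound}
|g(p^a)|\le 2\log\LL+\log(a+1).
\end{equation}

\begin{proposition}\label{prop-typical}
There are subsets $H_k^*\subset H_k$ with $|H_k^*|\sim|H_k|$ such that, uniformly for $f\in H_k^*$,
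\begin{gather}
\sum_{\substack{p^a\le k\\ |\lambda(p^a)|<\delta}}\frac1{p^a}\longrightarrow0,\label{eq-T1}\\
\frac1{\LL}\sum_{p\le k}\frac{g(p)^2}{p}\longrightarrow\sigma^2,\label{eq-T2}
\end{gather}
and, for each fixed real Dirichlet character $\chi$,
\begin{equation}\label{eq-T3}
\sum_{p\le\LL}\frac{1-\varsigma(p)\chi(p)}{p}\longrightarrow\infty.
\end{equation}
\end{proposition}

In this section $\EE$ and $\PP$ refer to the uniform probability measure on $H_k$.

\subsection{Small primes}

For all $n\ge1$ the Eichler--Selberg trace formula (see \cite{Se}) gives
\begin{equation}\label{eq-trace}
\EE\,\lambda(n)=\frac{\mathbf{1}_{n\text{ is a square}}}{\sqrt n}+O\!\left(\frac{n^2}{k}\right).
\end{equation}
Indeed, after division by $n^\kappa$ the identity term is $\frac{k-1}{12\sqrt n}$ for square $n$, the hyperbolic terms are $O(n)$, and the elliptic terms are bounded by a constant times the sum of the Hurwitz class numbers of $4n-t^2$ over $t^2<4n$, which is $O(n^2)$.

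The next lemma is a weak form of the effective equidistribution theorem of Murty and Sinha \cite{MS}.

\begin{lemma}\label{lem-small_ball}
For every prime $p$ and every interval $I\subset[0,\pi]$,
$$
\PP(\theta_p\in I)\ll|I|+\frac{\log p}{\log k}.
$$
For every $a\ge1$ and $t>0$,
$$
\PP\left(|\lambda(p^a)|<t\right)\ll t+\frac{\log p^a}{\log k}.
$$
\end{lemma}

\begin{proof}
We have $2\cos\theta=U_1(\theta)$ and $2\cos m\theta=U_m(\theta)-U_{m-2}(\theta)$ for $m\ge2$.
So \eqref{eq-trace} gives $\EE\cos m\theta_p\ll2^{-m/2}+p^{2m}/k$.
With $M=\lfloor\log k/(2\log p)\rfloor$ it follows that $\sum_{0\le m\le M}|\EE\cos m\theta_p|\ll1$.

Let $F(\theta)=\sum_{|m|\le M}(1-\frac{|m|}{M+1})e^{im\theta}$ be the Fej\'er kernel.
For any $\theta_0$ we get
$$
\EE\left[F(\theta_p-\theta_0)+F(\theta_p+\theta_0)\right]\ll1.
$$
Since $F\ge0$, and $F(\theta)\gg M+1$ for $|\theta|\le\frac1{M+1}$, each interval of length $\frac1{M+1}$ has probability $O(\frac1{M+1})$.
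Covering $I$ by such intervals proves the first claim.

For the second, note that $|\lambda(p^a)|\ge|\sin((a+1)\theta_p)|$.
The set on which $|\sin((a+1)\theta)|<t$ consists of at most $a+2$ intervals, of total length $O(t)$.
\end{proof}

\subsection{Large primes}

Fix $j\ge1$.
We use the following results.
\begin{enumerate}
\item[(a)] For $f\in H_k$, the lift $\sym^jf$ is a cuspidal automorphic representation of $\mathrm{GL}_{j+1}$ over $\mathbb{Q}$ \cite{NT}.
It is self-dual and unramified at all primes, and its central character is trivial.
Its Satake parameters at $p$ are $e^{i(j-2l)\theta_p}$ for $0\le l\le j$.
\item[(b)] If $f,f'\in H_k$ and $\sym^jf\not\simeq\sym^jf'$, then $L(s,\sym^jf\times\sym^jf')$ is entire \cite[Appendice]{MW}.
It has conductor $1$ and archimedean parameters $O_j(k)$.
By the convexity bound \cite[Chapter 5]{IK}, it is $O_j((k|s|)^{A_j})$ for $\Re s\ge\frac34$, where $A_j$ depends only on $j$.
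\end{enumerate}

\begin{lemma}\label{lem-injective}
If $f,f'\in H_k$ and $\sym^jf\simeq\sym^jf'$, then $f=f'$.
\end{lemma}

\begin{proof}
Let $\alpha^{\pm1}$ and $\alpha'^{\pm1}$ be the Satake parameters of $f$ and $f'$ at $p$.
The number $\alpha'^2$ is a quotient of two parameters of $\sym^jf'$, so $\alpha'^2=\alpha^{2a}$ for an integer $|a|\le j$.
Likewise $\alpha^2=\alpha'^{2a'}$ with $|a'|\le j$, and so $\alpha^{2(aa'-1)}=1$.
Hence either $\alpha$ is a root of unity of order at most $2(j^2+1)$, or $a=\pm1$ and $\lambda_f(p^2)=\lambda_{f'}(p^2)$.

By the Sato--Tate theorem for $f$ \cite{BLGHT}, the first alternative occurs on a set of primes of density zero, and therefore
$$
\sum_p\frac{\lambda_f(p^2)\lambda_{f'}(p^2)}{p^s}=(1+o(1))\log\frac1{s-1}\qquad\text{as }s\to1^+.
$$
So $L(s,\sym^2f\times\sym^2f')$ is not entire, and $\sym^2f\simeq\sym^2f'$.
By Ramakrishnan's theorem \cite[Theorem 4.1.2]{Ra}, $f'$ is then a twist of $f$ by a character.
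This character has order at most $2$, and it is unramified at every prime because both forms have level one.
It is therefore trivial.
\end{proof}

\begin{lemma}\label{lem-large_sieve}
Let $B=4(A_j+1)$.
For $N\ge k^B$, $\epsilon>0$ and any complex numbers $a_n$,
$$
\sum_{f\in H_k}\Big|\sideset{}{^\flat}\sum_{n\le N}a_n\lambda_f(n^j)\Big|^2\ll_{j,\epsilon}N^{1+\epsilon}\sum_{n\le N}|a_n|^2.
$$
\end{lemma}

\begin{proof}
We follow \cite{DK}.
Put
$$
\Delta(f,f')=\sideset{}{^\flat}\sum_{n\ge1}\lambda_f(n^j)\lambda_{f'}(n^j)e^{-n/N}.
$$
By duality it is enough to show that the matrix $(\Delta(f,f'))$ has operator norm $O_{j,\epsilon}(N^{1+\epsilon})$.
Its diagonal entries satisfy this bound by Deligne's theorem.

Let $f\ne f'$.
Comparing Euler factors, we have
$$
\sideset{}{^\flat}\sum_{n\ge1}\frac{\lambda_f(n^j)\lambda_{f'}(n^j)}{n^s}=L(s,\sym^jf\times\sym^jf')\prod_p\left(1+O_j(p^{-2\Re s})\right).
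$$
Each factor of the last product is a polynomial in $p^{-s}$, and the product is holomorphic and $O_j(1)$ for $\Re s\ge\frac34$.
By Lemma~\ref{lem-injective} and (b), we may integrate against $\Gamma(s)N^s$ and move the contour to $\Re s=\frac34$.
This gives $\Delta(f,f')\ll_jk^{A_j}N^{3/4}$.
The off-diagonal entries of each row thus have absolute values summing to $O_j(k^{A_j+1}N^{3/4})=O_j(N)$.
\end{proof}

\begin{lemma}\label{lem-large_primes}
Fix $0<\eta<1$ and $\phi\in C[0,\pi]$.
Then, in probability,
$$
\sum_{k^\eta<p\le k}\frac{\phi(\theta_p)}{p}\longrightarrow\log\frac1\eta\cdot\int\phi\dd\mu.
$$
\end{lemma}

\begin{proof}
For $\phi=1$ this is Mertens' theorem.
By uniform approximation it remains to treat $\phi=U_j$ with $j\ge1$.
In this proof implied constants depend on $j$ and $\eta$.
For $k^\eta\le P\le k$ let
$$
D_P(f)=\sum_{P<p\le\min(2P,k)}\frac{\lambda_f(p^j)}{p},
$$
and let $r=\lceil B/\eta\rceil$.
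When $D_P(f)^r$ is expanded, the terms with a repeated prime contribute $O(1/P)$.
Hence
$$
D_P(f)^r=\sideset{}{^\flat}\sum_{P^r<n\le(2P)^r}a_n\lambda_f(n^j)+O(1/P),
$$
where $0\le a_n\le r!/n$ and $a_n$ does not depend on $f$.

We have $\sum a_n^2\ll P^{-r}$ and $k^B\le(2P)^r\le(2k)^r$.
By Lemma~\ref{lem-large_sieve} with $\epsilon=1/(4r)$, the squares of the main terms sum to $O(k^{1/4})$ over $f\in H_k$.
So $|D_P(f)|\le(\log k)^{-2}$ for all but $O(k^{1/4}(\log k)^{4r})$ forms.
Adding up $O(\log k)$ dyadic ranges, we find that
$$
\sum_{k^\eta<p\le k}\frac{U_j(\theta_p)}{p}\ll\frac1{\log k}
$$
for all but $O(k^{1/2})$ forms.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-typical}}

It is enough to prove each of the three limits in probability.
Indeed, we then have countably many functions $Z_1,Z_2,\dots\ge0$ on $H_k$ which tend to $0$ in probability (for \eqref{eq-T3} we take reciprocals).
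The function $Z=\sum_i2^{-i}\min(1,Z_i)$ satisfies $\EE Z\to0$, and by Markov's inequality we may take $H_k^*=\{f:Z(f)\le(\EE Z)^{1/2}\}$.

\begin{proof}[Proof of \eqref{eq-T1}]
Fix $0<\eta<1$.
By Lemma~\ref{lem-small_ball}, the terms with $p^a\le k^\eta$ have expectation
$$
\ll\sum_{p^a\le k^\eta}\frac1{p^a}\left(\delta+\frac{\log p^a}{\log k}\right)\ll\delta\LL+\eta=\eta+o(1).
$$
The terms with $p^a>k^\eta$ and $a\ge2$ contribute $o(1)$ for every $f$.

For the primes in $(k^\eta,k]$, fix a continuous $\phi\ge0$ which equals $1$ near $\pi/2$ and has $\log(1/\eta)\int\phi\dd\mu<\eta$.
For large $k$, the inequality $|\lambda(p)|<\delta$ forces $\phi(\theta_p)=1$.
By Lemma~\ref{lem-large_primes}, these primes contribute at most $\eta$ with probability $1-o(1)$.
As $\eta$ is arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of \eqref{eq-T2}]
Fix $j\ge1$.
By \eqref{eq-trace},
$$
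\EE\Big|\sum_{p\le k^{1/(8j)}}\frac{\lambda(p^j)}{p}\Big|^2
\ll_j\sum_p\frac1{p^2}+\sum_{p,p'\le k}\frac{(pp')^{-1/2}+k^{-1/2}}{pp'}\ll1.
$$
The primes in $(k^{1/(8j)},k]$ change the inner sum by $O_j(1)$.
By uniform approximation, for every $\phi\in C[0,\pi]$ we have in probability
\begin{equation}\label{eq-log_ST}
\frac1\LL\sum_{p\le k}\frac{\phi(\theta_p)}{p}\longrightarrow\int\phi\dd\mu.
\end{equation}

Fix $K\ge1$ and let $\phi_K(\theta)=\min(\log^2|2\cos\theta|,K^2)$.
For large $k$ we have $g(p)^2\ge\phi_K(\theta_p)$, and Lemma~\ref{lem-small_ball} gives
\begin{align*}
\EE\left[g(p)^2-\phi_K(\theta_p)\right]
&=\int_K^{\log(1/\delta)}2t\,\PP\left(|\lambda(p)|<e^{-t}\right)\mathrm{d}t\\
&\ll Ke^{-K}+(\log\LL)^2\frac{\log p}{\log k}.
\end{align*}
Replacing $g(p)^2$ by $\phi_K(\theta_p)$ in \eqref{eq-T2} therefore causes an error with expectation $O(Ke^{-K})+o(1)$.
Now apply \eqref{eq-log_ST}, and use that $\int\phi_K\dd\mu\to\sigma^2$ as $K\to\infty$.
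\end{proof}

\begin{proof}[Proof of \eqref{eq-T3}]
Fix $P\ge2$.
The main term of \eqref{eq-trace} is multiplicative and vanishes at odd powers of primes.
So the law of $(\theta_p)_{p\le P}$ converges to a product measure whose factors are invariant under $\theta\mapsto\pi-\theta$.
By Lemma~\ref{lem-small_ball} the factors have no atoms.
The signs $(\varsigma(p))_{p\le P}$ are thus asymptotically independent and unbiased, and
$$
\limsup_{k\to\infty}\EE\Big|\sum_{p\le P}\frac{\varsigma(p)\chi(p)}{p}\Big|^2\le\sum_p\frac1{p^2}<1.
$$
Let $T=\sum_{p\le P}1/p$.
The terms of \eqref{eq-T3} are non-negative, so by Chebyshev's inequality that sum is at least $T/2$ with probability at least $1-4T^{-2}-o(1)$.
Finally, $T\to\infty$ as $P\to\infty$.
\end{proof}

\section{The zeros high in the cusp}\label{sec-zeros}

\subsection{Dominant terms}\label{subsec-dominant}

From now on we take an arbitrary $f\in H_k^*$ for each $k$, and an arbitrary $Y=Y(k)$ with $\sqrt k\le Y\lll k$.
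Since these choices are arbitrary, all limits below are uniform.
Put
$$
X=\frac{\kappa}{2\pi Y},\qquad b=\frac{\kappa}{X^2}\sim\frac{8\pi^2Y^2}{k},\qquad y_n=\frac{\kappa}{2\pi n}.
$$
Then $X\sim k/(4\pi Y)$ tends to infinity, $X\le\sqrt k$, and $y_n\ge Y$ exactly when $n\le X$.

We center $g$ by setting
$$
G(n)=g(n)-A,\qquad A=\sum_{p^a\le2X}\frac{g(p^a)}{p^a}\left(1-\frac1p\right)\ll\LL\log\LL.
$$
The Tur\'an--Kubilius inequality \cite[Chapter III.3]{Te} holds for every additive function with an absolute constant.
Together with \eqref{eq-g_bound} and \eqref{eq-T2} it gives
\begin{equation}\label{eq-TK}
\sum_{m\le2X}G(m)^2\ll X\sum_{p^a\le2X}\frac{g(p^a)^2}{p^a}\ll X\LL.
\end{equation}

Call $n$ \emph{clean} if $\log|\lambda(n)|=g(n)$.
For $K\ge1$, call $n\le X$ \emph{$K$-regular} if
$$
|G(m)|\le K\sqrt\LL\,(1+|m-n|)\qquad\text{for all }1\le m\le2X.
$$

\begin{lemma}\label{lem-regular}
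All but $o(X)$ integers $n\le2X$ are clean, and all but $O(X/K^2)$ integers $n\le X$ are $K$-regular.
\end{lemma}

\begin{proof}
An integer which is not clean is divisible by a prime power occurring in \eqref{eq-T1}.
This gives the first claim.
For the second, let
$$
W(n)=\sum_{m\le2X}\frac{G(m)^2}{(1+|m-n|)^2}.
$$
By \eqref{eq-TK} we have $\sum_{n\le X}W(n)\ll X\LL$, while $W(n)>K^2\LL$ whenever $n$ is not $K$-regular.
\end{proof}

We now expand $f$ around its $n$-th term.
Let $\psi(t)=t-1-\log t$, and substitute $q=e^{-2\pi y_n}w$.
Then
\begin{equation}\label{eq-local}
f=n^\kappa e^{A-\kappa}\,w^n\sum_{h\in\ZZ}c_hw^h,\qquad
c_h=\lambda(n+h)\,e^{-A-\kappa\psi(1+h/n)},
\end{equation}
with $c_h=0$ for $h\le-n$.

\begin{lemma}\label{lem-tail}
Let $n\le X$ be $K$-regular.
For large $k$,
$$
\log|c_h|\le\begin{cases}
K\sqrt\LL\,(1+|h|)-bh^2/4& n+h\le2X,\\
-Yh/2& n+h>2X.
\end{cases}
$$
If $n$ is also clean, then $\big|\log|c_0|\big|\le K\sqrt\LL$.
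\end{lemma}

\begin{proof}
We have $\psi(t)=\int_1^t\frac{s-1}{s}\dd s\ge\frac{(t-1)^2}{2\max(1,t)}$.
For $m=n+h\ge1$ this gives
$$
\kappa\psi(m/n)\ge\frac{\kappa h^2}{2n\max(m,n)}.
$$
If $m\le2X$, the right side is at least $bh^2/4$, and $\log|\lambda(m)|-A\le G(m)$.
If $m>2X$, then $h\ge m/2$, so the right side is at least $\kappa m/(8X)=\pi Ym/4$.
In that case
$$
\log|c_h|\le\log m+|A|-\pi Ym/4\le-Ym/2.
$$
Finally, $\log|c_0|=G(n)$ for clean $n$.
\end{proof}

Call $n$ \emph{dominant} if $|c_0|>\sum_{h\ne0}|c_h|$.
This property depends only on $f$ and $n$.

\begin{lemma}\label{lem-rouche}
If $n$ is dominant, then $N_f(y_n)=n-1$.
If $n$ and $n+1$ are both dominant, then $f$ has exactly one zero with $y_{n+1}\le\Im z\le y_n$ and $-\frac12<\Re z\le\frac12$.
This zero is simple and has $y_{n+1}<\Im z<y_n$.
Its real part is $0$ if $\varsigma(n)\ne\varsigma(n+1)$, and $\frac12$ otherwise.
\end{lemma}

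\begin{proof}
Let $r_n=e^{-2\pi y_n}$.
If $n$ is dominant, then by Rouch\'e's theorem $f$ has $n$ zeros in $|q|<r_n$, one of them at the origin, and none on $|q|=r_n$.
So if $n+1$ is dominant too, there is exactly one zero in $r_n<|q|<r_{n+1}$, counted with multiplicity.

The signs of $f$ at $q=r_n$ and $q=-r_n$ are $\varsigma(n)$ and $(-1)^n\varsigma(n)$, and similarly for $n+1$.
Hence $f$ changes sign on $(r_n,r_{n+1})$ if $\varsigma(n)\ne\varsigma(n+1)$, and on $(-r_{n+1},-r_n)$ otherwise.
\end{proof}

\subsection{Almost all zeros are real}

\begin{proof}[Proof of Theorem~\ref{thm-real}]
The hypothesis $Y_k\lll Y$ says that $b/\sqrt\LL\to\infty$.
Fix $K$.
If $n\le X$ is clean and $K$-regular, then Lemma~\ref{lem-tail} gives
$$
\sum_{h\ne0}\left|\frac{c_h}{c_0}\right|
\le\sum_{h\ne0}\exp\left(3K\sqrt\LL\,|h|-\frac{bh^2}{4}\right)+e^{K\sqrt\LL}\sum_{h\ge1}e^{-Yh/2}=o(1).
$$
So all such $n$ are dominant when $k$ is large.
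Since $K$ is arbitrary, Lemma~\ref{lem-regular} shows that all but $o(X)$ integers $n\le X$ are dominant.
By Lemma~\ref{lem-rouche}, $f$ has at least $X-o(X)$ simple real zeros in $\mathcal{F}_Y$.

The same argument with $Y/2$ in place of $Y$ shows that all but $o(X)$ integers $n\le2X$ are dominant.
In particular there is a dominant $n$ with $X\le n\le X+o(X)$.
Therefore $N_f(Y)\le N_f(y_n)\le X+o(X)$, and the theorem follows.
\end{proof}

The proof accounts for all but $o(X)$ of the zeros.
So in the range of Theorem~\ref{thm-real}, Lemma~\ref{lem-rouche} also gives
\begin{equation}\label{eq-R0}
\frac{R_f^0(Y)}{N_f(Y)}=\frac{1-C(X)}2+o(1),\qquad\text{where}\quad
C(x)=\frac1x\sum_{n\le x}\varsigma(n)\varsigma(n+1).
\end{equation}

\subsection{The critical height}

In this subsection $Y=\tau Y_k$ with $\tau>0$ fixed.
Put
$$
S=\sigma\sqrt\LL,\qquad\beta(u)=\frac{4\pi^2\tau^2}{\sigma u^2},
$$
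so that $b/(2S)\to\beta(1)$.
We begin with a limit theorem of Erd\H{o}s--Kac type.

\begin{lemma}\label{lem-CLT}
Fix an integer $H\ge1$ and $0<u_1<u_2\le1$.
Let $n$ be a uniformly random integer in $(u_1X,u_2X]$.
Then
$$
\left(n/X,\ (G(n+h)/S)_{|h|\le H}\right)
$$
converges in distribution to $(u,(\xi_h)_{|h|\le H})$, where $u$ is uniform on $(u_1,u_2)$ and independent of the $\xi_h$.
\end{lemma}

\begin{proof}
It suffices to prove convergence of the second component, since that can then be applied to every subinterval of $(u_1,u_2]$.
Let $P=X^{1/\LL}$ and
$$
G^*(m)=\sum_{2H<p\le P}g(p)\left(\mathbf{1}_{p\mid m}-\frac1p\right).
$$
By \eqref{eq-g_bound}, the mean of $|G(m)-G^*(m)|$ over $m\le2X$ is
$$
\ll\sum_{\substack{p\le2H\text{ or}\\P<p\le2X}}\frac{|g(p)|}{p}+\sum_p\frac{|g(p)|}{p^2}+\sum_p\sum_{a\ge2}\frac{|g(p^a)|}{p^a}\ll_H(\log\LL)^2=o(S).
$$
So we may replace $G$ by $G^*$.

A product of $r$ of the variables $G^*(n+h)$ expands into at most $P^r$ terms.
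Each is $O_r((\log\LL)^r)$ and is periodic in $n$ with period at most $P^r$.
Since $P^{2r}(\log\LL)^r/X\to0$, every mixed moment agrees up to $o(1)$ with its value in the model where the residues of $n$ modulo distinct primes are independent and uniform.

In this model $(G^*(n+h))_{|h|\le H}$ is a sum of independent vectors of mean zero, indexed by $p$.
A prime $p>2H$ divides at most one of the numbers $n+h$.
So by \eqref{eq-T2} and \eqref{eq-g_bound} the covariances are
$$
\sum_{2H<p\le P}g(p)^2\left(\frac{\mathbf{1}_{h=h'}}{p}-\frac1{p^2}\right)=S^2\left(\mathbf{1}_{h=h'}+o(1)\right).
$$
The joint cumulants of order $r\ge3$ are
$$
\ll_r\sum_{p\le P}\frac{|g(p)|^r}{p}\ll_r\LL(\log\LL)^{r-2}=o(S^r).
$$
The lemma follows by the method of moments.
\end{proof}

In the notation of \eqref{eq-local}, let $v_h=S^{-1}\log|c_h|$.
For $j\ge1$ and $0<\epsilon<1$, we say that $n$ \emph{starts a $(j,\epsilon)$-edge} if $c_0c_j\ne0$ and the slope $t=(v_j-v_0)/j$ satisfies
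\begin{equation}\label{eq-edge}
|t|<\frac1\epsilon,\qquad v_h<v_0+th-\epsilon(1+|h|)\quad\text{for all }h\ne0,j.
\end{equation}
The constant $A$ cancels from these conditions, so they do not depend on $\tau$.
They imply that $[n,n+j]$ is an edge of the Newton polygon of $f$, by which we mean the least concave majorant of $m\mapsto\log|\lambda(m)m^\kappa|$.
In particular, two different such intervals have disjoint interiors.

\begin{lemma}\label{lem-edge_zeros}
Fix $j$ and $\epsilon$, let $k$ be large, and suppose that $n\le X$ starts a $(j,\epsilon)$-edge.
List the zeros of $f$ in $|q|<1$ by increasing modulus, with multiplicity, beginning with $q=0$.
Then the zeros numbered $n+1,\dots,n+j$ have height $y_n+O(S/\epsilon)$.
Exactly one of them is real if $j$ is odd, and at most two are real if $j$ is even.
\end{lemma}

\begin{proof}
Put $w=e^{-St}\zeta$ in \eqref{eq-local}, so that $\zeta$ is a positive multiple of $q$.
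For $\frac12\le|\zeta|\le2$, condition \eqref{eq-edge} gives
$$
\frac1{c_0}\sum_hc_hw^h=1\pm\zeta^j+O\Big(\sum_he^{-\epsilon S(1+|h|)}2^{|h|}\Big)=1\pm\zeta^j+o(1).
$$
By Rouch\'e's theorem, $f$ has $n$ zeros in $|\zeta|<\frac12$ and $n+j$ zeros in $|\zeta|<2$.
The annulus between these circles lies at height $y_n+O(S/\epsilon)$.

By Rouch\'e's theorem again, a small fixed disc around each root of $1\pm\zeta^j$ contains exactly one zero of $f$.
If the root is real, that zero is real, because the zeros of $f$ are symmetric under conjugation.
Otherwise the disc misses the real axis.
It remains to count the real roots of $1\pm\zeta^j$.
\end{proof}

\begin{lemma}\label{lem-edge_count}
Fix $j\ge1$ and $0<u_1<u_2\le1$.
Let $M(\epsilon)$ be the number of $n\in(u_1X,u_2X]$ which start a $(j,\epsilon)$-edge.
Then
$$
\lim_{\epsilon\to0}\ \liminf_{k\to\infty}\frac{M(\epsilon)}{X}\ge\int_{u_1}^{u_2}e_j(\beta(u))\dd u.
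$$
\end{lemma}

\begin{proof}
Fix $\epsilon$ and $K$.
Since $b\asymp_\tau S$, Lemma~\ref{lem-tail} provides $H=H(j,\epsilon,K,\tau)\ge j$ with the following property.
If $k$ is large, $n$ is clean and $K$-regular, and $|t|<1/\epsilon$, then the inequalities \eqref{eq-edge} hold automatically for $|h|>H$.

Let $n$ be uniformly random in $(u_1X,u_2X]$.
With probability $1-o(1)$ all $n+h$ with $|h|\le H$ are clean, and then Taylor's formula gives
$$
v_h=\frac{G(n+h)-\kappa\psi(1+h/n)}{S}=\frac{G(n+h)}{S}-\beta(n/X)h^2+o(1).
$$
By Lemma~\ref{lem-CLT}, the vector $(v_h)_{|h|\le H}$ converges in distribution to $(V_h)_{|h|\le H}$, where $V_h=\xi_h-\beta(u)h^2$.

Let $\varpi(\epsilon)$ be the probability that the whole sequence $(V_h)_{h\in\ZZ}$ satisfies \eqref{eq-edge}.
The conditions in \eqref{eq-edge} with $|h|\le H$ define an open set.
So by Lemma~\ref{lem-regular},
$$
\liminf_{k\to\infty}\frac{M(\epsilon)}X\ge(u_2-u_1)\varpi(\epsilon)-O(K^{-2}),
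$$
and we may let $K\to\infty$.

Almost surely $V_h/|h|\to-\infty$ as $|h|\to\infty$.
When this holds, if the line through $(0,V_0)$ and $(j,V_j)$ passes strictly above all the other points, then \eqref{eq-edge} holds for all small $\epsilon$.
Hence $(u_2-u_1)\varpi(\epsilon)$ increases to the stated integral as $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-threshold}]
We first examine the constants.
Almost surely no three of the points $(h,\xi_h-\beta h^2)$ are collinear, and their least concave majorant has vertices arbitrarily far out in both directions.
So $[0,1]$ lies in exactly one edge.
Translating $h$ changes $\beta h^2$ by an affine function, so $[a,a+j]$ is an edge with probability $e_j(\beta)$ for every $a\in\ZZ$.
It follows that
\begin{equation}\label{eq-total}
\sum_{j\ge1}je_j(\beta)=1,\qquad\sum_{j\ge1}jE_j(\tau)=1.
\end{equation}

Each $e_j(\beta)$ is positive.
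Indeed, if $T$ is large enough, then $[0,j]$ is an edge whenever $\xi_0,\xi_j\in[T,T+1]$ and $\xi_h\le|h|$ for all other $h$, and this event has positive probability.
Thus $\rho_-\ge E_1>0$, and \eqref{eq-total} gives $1-\rho_+\ge2E_3>0$.

As $\beta\to\infty$ we have $e_1(\beta)\to1$, since $\sup_h|\xi_h|/(1+|h|)$ is almost surely finite.
The sum $\sum_je_j(\beta)$ is the probability that $0$ is a vertex, which requires
$$
\xi_0>\tfrac12(\xi_h+\xi_{-h})-\beta h^2\qquad\text{for all }h\ge1.
$$
This probability tends to $0$ as $\beta\to0$, because $\sup_h(\xi_h+\xi_{-h})=\infty$ almost surely.
The limits of $\rho_\pm$ follow by dominated convergence.

We turn to the zeros.
Fix $0<\eta<\frac14$.
Apply Lemmas~\ref{lem-edge_zeros} and~\ref{lem-edge_count} with $\tau/2$ in place of $\tau$, which doubles $X$.
For some fixed $\epsilon$ and all large $k$, we find $n\in((1+\eta)X,(1+2\eta)X]$ which starts a $(1,\epsilon)$-edge.
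The zero numbered $n+1$ has height $y_n+O(S/\epsilon)<Y$.
So $N_f(Y)\le(1+2\eta)X$, and hence
\begin{equation}\label{eq-N_upper}
N_f(Y)\le X+o(X).
\end{equation}

Now fix $J$ and a small $\epsilon$, and consider the $(j,\epsilon)$-edges with $j\le J$ which start in $(\eta X,(1-\eta)X]$.
By Lemma~\ref{lem-edge_zeros} they give disjoint sets of zeros, all in $\mathcal{F}_Y$.
An edge with $j$ odd gives one real zero and $j-1$ non-real zeros.
An edge with $j$ even gives $j$ zeros, of which at least $j-2$ are non-real.
We apply Lemma~\ref{lem-edge_count}, and then let $\epsilon\to0$, $\eta\to0$ and $J\to\infty$.
By \eqref{eq-total} this gives
$$
\frac{N_f(Y)}X\ge1-o(1),\qquad
\frac{R_f(Y)}X\ge\rho_--o(1),\qquad
\frac{N_f(Y)-R_f(Y)}X\ge1-\rho_+-o(1).
$$
Together with \eqref{eq-N_upper} this proves the theorem.
\end{proof}

\subsection{Equal division between the two lines}

By \eqref{eq-R0}, we must show that $C(x)$ is small for most $x$.
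For multiplicative functions $g_1,g_2$ bounded by $1$, let
$$
\DD(g_1,g_2;N)^2=\sum_{p\le N}\frac{1-\Re g_1(p)\overline{g_2(p)}}{p}.
$$
Let $\mathcal{M}(N,Q)$ be the infimum of $\DD(\varsigma,\chi(n)n^{it};N)^2$ over $|t|\le N$ and Dirichlet characters $\chi$ of modulus at most $Q$.
We use two results of Matom\"aki, Radziwi{\l}{\l} and Tao \cite[Theorem 1.7 and Lemma C.1]{MRT}.
Both are uniform over multiplicative functions $\varsigma$ with values in $[-1,1]$.
\begin{enumerate}
\item[(c)] Let $N\ge H\ge10$, $\alpha\in\RR$ and $Q=\min((\log N)^{1/125},(\log H)^5)$. Then
\begin{multline*}
\frac1{HN}\int_0^N\Big|\sum_{x\le n\le x+H}\varsigma(n)e(\alpha n)\Big|\dd x\\
\ll e^{-\mathcal{M}(N,Q)/20}+\frac{\log\log H}{\log H}+(\log N)^{-1/700}.
\end{multline*}
\item[(d)] Let $|t|\le N$. If $\chi$ is not real or $|t|\ge1$, then
$$
\DD(\varsigma,\chi(n)n^{it};N)\ge\tfrac14\sqrt{\log\log N}-O_\chi(1).
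$$
Otherwise $\DD(\varsigma,\chi(n)n^{it};N)\ge\frac13\DD(\varsigma,\chi;N)-O_\chi(1)$.
\end{enumerate}
By (d) and \eqref{eq-T3}, we have $\mathcal{M}(N,Q)\to\infty$ for fixed $Q$ and any $N=N(k)\ge\LL$.

Let $\mathcal{P}_m$ be the set of primes in $(2^m,2^{m+1}]$, so that $|\mathcal{P}_m|\asymp2^m/m$.

\begin{lemma}\label{lem-entropy}
Fix an integer $M\ge10$.
For all sufficiently large $k$ and all $N\ge\LL$,
$$
\sum_{4\le m\le M}\frac1m\cdot\frac1{|\mathcal{P}_m|}\sum_{p\in\mathcal{P}_m}|C(N/p)|\ll\sqrt{\log M},
$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
It suffices to bound the upper limit along an arbitrary sequence $N=N(k)\ge\LL$.
Let $n$ be a uniformly random integer in $[1,N]$.
After passing to a subsequence, the joint law of $(\varsigma(n+l))_{l\ge0}$ and $(n\bmod p)_p$ converges to that of random variables $(x_l)_{l\ge0}$ and $(r_p)_p$.
In this proof $\EE$ refers to this limit law.
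The $r_p$ are independent and uniform, and the law is invariant under $(x_l,r_p)\mapsto(x_{l+1},r_p+1)$.

We have $\varsigma(pa)\varsigma(pa+p)=\varsigma(a)\varsigma(a+1)$ unless $p\mid a(a+1)$.
So for fixed $p$,
\begin{equation}\label{eq-C_split}
C(N/p)=\gamma_p+\Delta_p+O(1/p)+o(1),
\end{equation}
where
$$
\gamma_p=\EE[x_0x_p],\qquad\Delta_p=\EE\left[(p\mathbf{1}_{r_p=0}-1)x_0x_p\right].
$$

We first bound $\gamma_p$.
Let $\nu$ be the spectral measure of the stationary sequence $(x_l)$, so that $\nu$ is a probability measure on $\RR/\ZZ$ and $\gamma_p=\int e(p\vartheta)\dd\nu(\vartheta)$.
By (c), for every integer $H\ge10$ and every $\alpha$,
$$
\int\Big|\frac1H\sum_{l<H}e(l(\vartheta-\alpha))\Big|^2\dd\nu(\vartheta)
=\EE\Big|\frac1H\sum_{l<H}x_le(-l\alpha)\Big|^2\ll\frac{\log\log H}{\log H}.
$$
Taking $H=2^m$, we see that every arc of length $2^{-m}$ has $\nu$-measure $O(m^{-1}\log m)$.

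Let $K_m(\alpha)=|\mathcal{P}_m|^{-1}\sum_{p\in\mathcal{P}_m}e(p\alpha)$.
By the upper bound sieve for prime pairs, the equation $p_1-p_2=p_3-p_4$ has $O(2^{3m}/m^4)$ solutions in $\mathcal{P}_m$.
So $\int_0^1|K_m|^4\ll2^{-m}$.
Since also $K_m'\ll2^m$, for $0<\epsilon<1$ the set where $|K_m|>\epsilon$ is covered by $O(\epsilon^{-5})$ arcs of length $2^{-m}$.
With $\epsilon=m^{-1/7}$ this gives
\begin{equation}\label{eq-gamma}
\frac1{|\mathcal{P}_m|}\sum_{p\in\mathcal{P}_m}\gamma_p^2
=\iint K_m(\vartheta-\vartheta')\dd\nu(\vartheta)\dd\nu(\vartheta')
\ll\epsilon+\frac{\log m}{\epsilon^5m}\ll m^{-1/7}.
\end{equation}

We now bound $\Delta_p$.
Write $\mathsf{H}$ for Shannon entropy and $\mathsf{I}$ for mutual information, and let
$$
\mathbf{x}_m=(x_l)_{0\le l<2^{m+2}},\qquad\mathbf{r}_m=(r_p)_{p\in\mathcal{P}_m},\qquad\mathbf{r}_{<m}=(r_p)_{p\le2^m}.
$$
By subadditivity and shift invariance,
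\begin{align*}
\mathsf{H}(\mathbf{x}_{m+1}\mid\mathbf{r}_{<m+1})
&\le2\mathsf{H}(\mathbf{x}_m\mid\mathbf{r}_{<m+1})\\
&=2\mathsf{H}(\mathbf{x}_m\mid\mathbf{r}_{<m})-2\mathsf{I}(\mathbf{x}_m;\mathbf{r}_m\mid\mathbf{r}_{<m}).
\end{align*}
Since $\mathbf{r}_m$ is independent of $\mathbf{r}_{<m}$, the conditional information here is at least $I_m=\mathsf{I}(\mathbf{x}_m;\mathbf{r}_m)$.
Dividing by $2^{m+1}$ and telescoping, we get $\sum_m2^{-m}I_m\ll1$.

Consider the random variable
$$
\Phi_m=\frac1{|\mathcal{P}_m|}\sum_{p\in\mathcal{P}_m}\operatorname{sgn}(\Delta_p)\,2^{-m}\sum_{0\le l<2^m}(p\mathbf{1}_{r_p=-l}-1)x_lx_{l+p}.
$$
By shift invariance, $\EE\Phi_m$ is the average of $|\Delta_p|$ over $\mathcal{P}_m$.
If $\mathbf{x}_m$ is frozen and $\mathbf{r}_m$ is uniform, then $\Phi_m$ is an average of $|\mathcal{P}_m|$ independent variables of mean zero, each bounded by $3$.
The Donsker--Varadhan inequality and Hoeffding's lemma therefore give
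$$
s\,\EE\Phi_m\le I_m+\frac{9s^2}{2|\mathcal{P}_m|}\qquad\text{for all }s>0.
$$
Optimizing $s$, we get $(\EE\Phi_m)^2\ll m2^{-m}I_m$, and hence
\begin{equation}\label{eq-Delta}
\sum_{m\ge4}\frac1m\Big(\frac1{|\mathcal{P}_m|}\sum_{p\in\mathcal{P}_m}|\Delta_p|\Big)^2\ll1.
\end{equation}

Finally, insert \eqref{eq-C_split} into the sum in the lemma.
By Cauchy--Schwarz and \eqref{eq-Delta}, the terms $\Delta_p$ contribute $O(\sqrt{\log M})$.
By \eqref{eq-gamma}, the terms $\gamma_p$ contribute $\ll\sum_mm^{-15/14}\ll1$.
The terms $O(1/p)$ also contribute $O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-split}]
Let $X'=\kappa/(2\pi Y')$ and $X''=\kappa/(2\pi Y'')$.
Then $X''\ge\LL$ for large $k$, and $X'/X''=Y''/Y'\to\infty$.

Fix $M$, and integrate Lemma~\ref{lem-entropy} over $N\in[X'',X']$ against $\mathrm{d}N/N$.
Since $|C|\le1$, replacing $C(N/p)$ by $C(N)$ changes each integral by at most $2\log p$.
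So
$$
\log M\int_{X''}^{X'}|C(x)|\frac{\mathrm{d}x}{x}\ll\sqrt{\log M}\,\log\frac{X'}{X''}+O_M(1).
$$
As $M$ is arbitrary, the integral is $o(\log(X'/X''))$.

The estimate \eqref{eq-R0} holds for every sequence $Y\in[Y',Y'']$, hence uniformly on this interval.
This proves the theorem for the line $\Re z=0$.
The statement for $\Re z=\frac12$ then follows from Theorem~\ref{thm-real}.
\end{proof}

\end{document}
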